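\documentclass[11pt,reqno]{article}
\usepackage[a4paper,hmargin=2.4cm,vmargin=3cm]{geometry}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\cJ}{\mathcal{J}}
\newcommand{\eps}{\varepsilon}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{prop}[lemma]{Proposition}
\theoremstyle{remark}
\newtheorem{Ex}{Example}
\theoremstyle{definition}
\newtheorem{definition}{Definition}

\begin{document}
\title{Convergent Birkhoff normal forms\\ without analytic first integrals}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $T$ be a real-analytic integrable twist map near the origin of the plane,
other than a rotation, with irrational rotation number at the origin. We
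construct a real-analytic area-preserving germ whose Birkhoff normal form is $T$
and which has no non-constant analytic first integral. Thus a convergent,
non-degenerate normal form at a Diophantine elliptic fixed point does not imply
analytic integrability, which answers a question of Krikorian. The germ can be
made conjugate to $T$ in any prescribed non-analytic Carleman class. There are
similar examples in every dimension.
\end{abstract}

\section{Introduction}
This note concerns real-analytic area-preserving germs
$F:(\R^2,0)\to(\R^2,0)$ whose linear part is the rotation through an angle
$2\pi\omega_0$, with $\omega_0$ irrational. Such a germ is formally conjugate to
an integrable map, its Birkhoff normal form (Definition~\ref{def:bnf}). We are
motivated by a question of Krikorian \cite[\S1.1]{Kr}: if the frequency is
Diophantine and the normal form is non-degenerate and convergent, must the system
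be real-analytically integrable near the origin? Earlier, Eliasson, Fayad and
Krikorian \cite{EFK} had asked, in the setting of invariant tori, whether a
non-integrable system can have a convergent normal form.

Theorem~\ref{thm:1} below shows that the answer to Krikorian's question is
negative. This is so in the plane, for every irrational frequency and for
\emph{every} convergent normal form other than a rotation. In particular, the
twist condition does not help.

\begin{definition}\label{def:bnf}
Let $I=(x^2+y^2)/2$ be the action. For a real power series $\omega(I)$, put
\[ T_\omega:\ x+iy\longmapsto e^{2\pi i\omega(I)}(x+iy). \]
By Birkhoff's theorem \cite{Bi}, there is a unique formal series $\omega$ with
$\omega(0)=\omega_0$ such that $F=\Phi\circ T_\omega\circ\Phi^{-1}$ for some
formal area-preserving $\Phi$ tangent to the identity. We call $T_\omega$ the
\emph{Birkhoff normal form} of $F$, and $\Phi$ a \emph{normalizing
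transformation}. The \emph{twist condition} is $\omega'(0)\neq0$. A
\emph{first integral} of $F$ is a germ of a function $G$ with $G\circ F=G$.
\end{definition}

If some normalizing transformation converges, then $I\circ\Phi^{-1}$ is an
analytic first integral. Conversely, analytic integrability implies the existence
of a convergent normalizing transformation \cite{Ito}. As a rule, the
transformation diverges \cite{Si}, and so does the normal form itself
\cite{PM,Kr}. The known consequences of the convergence of the normal form point
towards integrability. By the theorem of R\"ussmann and Bruno \cite{Ru,Br,Ru2},
if $\omega_0$ is Diophantine and $\omega$ is constant, then $F$ is analytically
conjugate to a rotation. For a related result with non-linear normal forms of a
special shape, see \cite{LS}. Krikorian \cite{Kr} proved that, for twist maps,
convergence forces the complement of the invariant circles to have abnormally
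small measure. In the opposite direction, Farr\'e and Fayad \cite{FF} found
unstable Diophantine tori with convergent normal forms. These examples need at
least three degrees of freedom, and their normal forms are degenerate.

Our construction has a point of resemblance with the study of the equation $f(x)=g(x^k)$ by Buhovsky, Kiro
and Sodin \cite{BKS}. For even $k$, the function $g$ is seen only on a half-line.
They showed that its regularity there is described by bounds that deteriorate at
the endpoint, and that the substitution leads from such bounds back to an
ordinary Carleman class. Bounds of this kind leave room for singularities on the
other half-line, accumulating at the origin (Example~\ref{ex:1}). The action is a
power substitution with $k=2$. We shall place the singularities of the
normalizing transformation on the half-line $I<0$, at points where $\omega(I)$ is
rational.

The substitution
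enters twice. First, after we put $I=-s^2$, complex conjugation acts on the angle
by $\theta\mapsto\bar\theta+\pi$. This involution has no fixed points, and so it
is compatible with resonant perturbations that do not change the normal form
(Proposition~\ref{prop:moments}). Second, a singularity at $I<0$ lies at distance
at least $\sqrt{|I|}$ from the real plane, and this yields the Carleman estimates
of Theorem~\ref{thm:2}.

\medskip
To assemble the perturbations into one analytic map, we deform the complex
structure and apply the Newlander--Nirenberg theorem. This device is not new. It
was used by Malgrange \cite{Ma} to realize the moduli of parabolic germs, and by
Berger \cite{Be} to construct analytic symplectic maps. In Section~\ref{sec:thm2}
we also use Dyn'kin's method of pseudoanalytic extension \cite{Dy}.

\section{Results}
\begin{theorem}\label{thm:1}
Let $\omega$ be a non-constant convergent real power series such that $\omega(0)$
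is irrational. There exists a real-analytic area-preserving germ
$F:(\R^2,0)\to(\R^2,0)$ whose Birkhoff normal form is $T_\omega$ and whose only
analytic first integrals are the constants. In particular, every normalizing
transformation of $F$ diverges.
\end{theorem}

For instance, one may take $\omega(I)=\frac{\sqrt5-1}{2}+I$. Together with the
R\"ussmann--Bruno theorem, this gives a complete alternative at a Diophantine
frequency: a convergent normal form $T_\omega$ is analytically conjugate to all
the germs having this normal form if and only if it is a rotation.

The proof rests on the following fact about functions of one variable. Put
\[ \Sigma_L=\{\theta\in\C/2\pi\Z:\ |\im\theta|<L\},\qquad
f^*(\theta)=\overline{f(\bar\theta+\pi)} . \]

\begin{prop}\label{prop:moments}
For every $L>0$ there exists a non-constant holomorphic function $V$ on
$\Sigma_L$ such that $V^*=V$ and
\begin{equation}\label{eq:moments}
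\int_0^{2\pi}V(\theta)^k\,d\theta=0,\qquad k=1,2,\dots
\end{equation}
\end{prop}

The next theorem shows that there are many germs as in Theorem~\ref{thm:1}, and
that they come as close to analytic integrability as Carleman classes can
measure.

\begin{definition}
Let $M=(M_n)_{n\ge0}$ be a positive sequence. A smooth germ is of \emph{class
$C^M$} if, on a fixed neighbourhood of the origin, its derivatives of order $n$
are bounded by $C^{n+1}M_n$ for some $C$ and all $n$. We assume throughout that
\begin{equation}\label{eq:M}
(M_n/n!)^{1/n}\to\infty .
\end{equation}
Then the non-decreasing function $h(t)=\inf_{n\ge0}M_nt^n/n!$ is positive for
$t>0$.
\end{definition}

\begin{theorem}\label{thm:2}
Let $\omega$ be as in Theorem~\ref{thm:1}, and let $M$ satisfy \eqref{eq:M}.
There is a family, of the cardinality of the continuum, of germs $F$ as in
Theorem~\ref{thm:1} with the following properties.
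\begin{enumerate}
\item[(i)] Each of them equals $\Phi\circ T_\omega\circ\Phi^{-1}$, where $\Phi$
is an area-preserving diffeomorphism of class $C^M$, analytic away from the
origin.
\item[(ii)] No two of them are conjugate by an analytic area-preserving germ.
\end{enumerate}
\end{theorem}

The class $C^M$ may be quasianalytic, as for $M_n=n!\log^n(n+e)$. By (i), a
punctured neighbourhood of the origin is foliated by analytic invariant circles,
and the obstruction to analytic integrability is not visible in the real orbits.
Thus our examples do not bear on the weaker question of whether convergence
implies \emph{smooth} integrability. Nor do we claim anything about invariant
tori or autonomous Hamiltonians. Fixed points of maps in higher dimensions are
treated in the last section.

\medskip
We end this section with two examples. The first is a scalar model of $\Phi$ as a
function of the action. The second explains why we need negative actions.

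\begin{Ex}\label{ex:1}
Let $I_j$ be negative numbers increasing to $0$, let
$0<\eps_j\le2^{-j}|I_j|\,h(\sqrt{|I_j|})$, and consider the Borel series
\[ g(I)=\sum_{j\ge1}\frac{\eps_j}{I-I_j}. \]
It is smooth on $[0,\infty)$, and has no analytic continuation through $0$. Since
$I+|I_j|\ge\sqrt{I|I_j|}$ for $I>0$, we have
\[ |g^{(n)}(I)|\le n!\sum_{j\ge1}2^{-j}\frac{h(\sqrt{|I_j|})}{(I|I_j|)^{n/2}}
\le\frac{M_n}{I^{n/2}} . \]
These are the bounds that define the non-homogeneous class $C^M_{1/2}$ of
\cite{BKS}. The same threshold $h(\sqrt{|I_j|})$ will appear in \eqref{eq:small}.
\end{Ex}

\begin{Ex}\label{ex:2}
At a resonance with $I>0$, the condition $V^*=V$ would be replaced by the
requirement that $V$ be real on the real axis. Then \eqref{eq:moments} with $k=2$
gives $V=0$. Also, the function in Proposition~\ref{prop:moments} cannot be a
trigonometric polynomial. Indeed, by a theorem of Duistermaat and van der Kallen
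\cite{DK}, a trigonometric polynomial satisfying \eqref{eq:moments} has only
positive or only negative frequencies, whereas $V\mapsto V^*$ exchanges the two.
\end{Ex}

\section{Proposition~\ref{prop:moments}}
We first find a function that is small on a curve homologous to the real circle,
so that its moments are small. Then we remove the moments by a small change of
variable. In this section, $C$ denotes constants that depend only on $L$.

\begin{proof}[Proof of Proposition~\ref{prop:moments}]
Let $\tau(\theta)=\bar\theta+\pi$ and $A=4L+12$. The closed curve
\[ \Gamma=\{t+iA\cos t:\ 0\le t\le2\pi\}\subset\C/2\pi\Z \]
is invariant under $\tau$. Let $D$ be the closed disc of radius $1$ about
$a=iA/4$. It lies above $\Sigma_{L+2}$, and it lies below $\Gamma$, since
$A/4+1<A\cos1$. Hence $\tau(D)$ lies below $\Sigma_{L+2}$ and above $\Gamma$.

The map $\theta\mapsto e^{i\theta}$ sends $\Gamma\cup D\cup\tau(D)$ to a compact
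set whose complement in the Riemann sphere has two components, one containing $0$
and the other $\infty$. Let $\delta>0$ be small. By Runge's theorem, some
trigonometric polynomial $W$ approximates to within $\delta$ the function equal
to $0$ on $\Gamma$, to $\theta-a$ on $D$, and to $(\theta-a)^*$ on $\tau(D)$.
Replacing $W$ by $(W+W^*)/2$, we obtain
\[ W^*=W,\qquad |W|\le\delta\ \text{ on }\Gamma,\qquad
|W-(\theta-a)|\le\delta\ \text{ on }D. \]
For small $\delta$, the function $W$ is univalent in $|\theta-a|<3/4$. There the
equation $|W|=1/2$ defines a simple closed curve $\gamma$, which we orient
positively.

Consider the Banach space of complex sequences $c=(c_k)_{k\ge1}$ with norm
$\|c\|=\sum 2^k|c_k|$. For $\theta$ outside $\gamma$, put
\[ \psi_c(\theta)=\frac1{2\pi i}\oint_\gamma\frac12\cot\frac{\theta-s}{2}\;
\sum_{k\ge1}\frac{c_k}{W(s)^{k+1}}\,dW(s). \]
This function is holomorphic on the cylinder outside $\gamma$, and
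\begin{equation}\label{eq:psi}
|\psi_c|\le C\|c\|\quad\text{on }\Gamma\cup\Sigma_{L+1}.
\end{equation}
The integral of $\cot\frac{\theta-s}2$ over $0\le\theta\le2\pi$ does not depend
on $s\in\gamma$, and the sum has no term in $W^{-1}$. Therefore
$\int_0^{2\pi}\psi_c\,d\theta=0$.

Changing the order of integration and using the residue theorem, we get
\[ \oint_{\partial D}W^k\psi_c\,d\theta
=\oint_\gamma W^k\sum_{\ell\ge1}\frac{c_\ell}{W^{\ell+1}}\,dW=2\pi i\,c_k,
\qquad k\ge1. \]
In the cylinder with the interior of $\gamma$ removed, the real circle is
homologous to $\Gamma+\partial D$. Hence
\begin{equation}\label{eq:deform}
\int_0^{2\pi}W^k\left(\tfrac12+\psi_c\right)d\theta
=2\pi i\,c_k+\int_\Gamma W^k\left(\tfrac12+\psi_c\right)d\theta,\qquad k\ge1 .
\end{equation}
By \eqref{eq:psi} and the bound $|W|\le\delta$ on $\Gamma$, the affine map
\[ c\longmapsto\left(-\frac1{2\pi i}\int_\Gamma
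W^k\left(\tfrac12+\psi_c\right)d\theta\right)_{k\ge1} \]
has Lipschitz constant at most $C\sum_{k\ge1}(2\delta)^k\le C\delta$, and its
value at $0$ has norm at most $C\delta$. For small $\delta$ it has a fixed point
$c$, with $\|c\|\le C\delta$. For this $c$, all the integrals on the left of
\eqref{eq:deform} vanish. Since $W^*=W$, and since the integral of $f^*$ over the
real circle is conjugate to that of $f$, they also vanish with $\psi_c^*$ in
place of $\psi_c$. Adding, we find that
\begin{equation}\label{eq:density}
\int_0^{2\pi}W^k\,(1+\psi_c+\psi_c^*)\,d\theta=0,\qquad k\ge1.
\end{equation}

Finally, let $u_0$ be the primitive of $\psi_c+\psi_c^*$ on $\Sigma_{L+1}$ with
zero mean, and let $u(\theta)=\theta+u_0(\theta)$. We have $u_0^*=u_0$, so $u$
commutes with $\tau$. Also $|u_0|+|u_0'|\le C\delta$. Thus, for small $\delta$,
the map $u$ embeds $\Sigma_{L+1}$ into the cylinder, its image contains
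$\Sigma_L$, and it sends the real circle into $\Sigma_L$. The function
$V=W\circ u^{-1}$ is non-constant and satisfies $V^*=V$. By Cauchy's theorem and
\eqref{eq:density},
\[ \int_0^{2\pi}V^k\,d\theta=\int_0^{2\pi}W^k\,u'\,d\theta=0,\qquad k\ge1.
\qedhere \]
\end{proof}

\section{Theorem~\ref{thm:1}}\label{sec:thm1}
Fix $\omega$, and fix a sequence $M$ satisfying \eqref{eq:M}. (The choice of $M$
matters only for Theorem~\ref{thm:2}.) We work in $\C^2$, with coordinates
$z=(x,y)$, complex conjugation $\sigma$, and the form $\varpi=dx\wedge dy$. In
terms of $\xi=(x+iy)/\sqrt2$ and $\eta=(x-iy)/\sqrt2$, the action is $I=\xi\eta$,
and $T=T_\omega$ is given by
\[ T(\xi,\eta)=\left(e^{2\pi i\omega(I)}\xi,\ e^{-2\pi i\omega(I)}\eta\right). \]
Choose a disc about $I=0$ on which $\omega$ is holomorphic and
$|\im\omega|\le1/(4\pi)$. Let $\mathbb B$ be a closed ball about the origin of
$\C^2$ on which $I$ takes values in this disc.

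The function $\omega$ is not constant, and fractions with odd denominators are
dense. Hence there are numbers $I_j<0$, $j\ge1$, such that
\[ |I_{j+1}|\le\frac{|I_j|}4,\qquad \omega'(I_j)\ne0,\qquad
\omega(I_j)=\frac{p_j}{q_j}\quad\text{with $q_j>0$ odd}. \]
The discs $D_j=\{|I-I_j|<|I_j|/4\}$ are disjoint, and we may assume that they lie
in the disc chosen above. Over $D_j$ we substitute
\[ I=-s^2\quad(\re s>0),\qquad \xi=se^{i\theta},\qquad\eta=-se^{-i\theta}, \]
and use $(\theta,I)\in(\C/2\pi\Z)\times D_j$ as coordinates. Since $\sigma$ sends
$(\xi,\eta)$ to $(\bar\eta,\bar\xi)$, we have
\begin{equation}\label{eq:coord}
\varpi=dI\wedge d\theta,\qquad T(\theta,I)=(\theta+2\pi\omega(I),I),\qquad
\sigma(\theta,I)=(\bar\theta+\pi,\bar I).
\end{equation}
Note that $T$ changes $\im\theta$ by at most $1/2$.

We first perturb $T$ near one resonance. Fix $j$, and omit it from the notation
where possible. The function
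\[ K_0(I)=2\pi\int_{I_j}^I\left(\omega(t)-\frac pq\right)dt \]
has a non-degenerate critical point at $I_j$. So $K_0=\pm\kappa^2$, where
$\kappa=\kappa(I)$ is a holomorphic coordinate centred at $I_j$ and real for real
$I$. Choose $r>0$ so that $\kappa$ maps a neighbourhood of $I_j$, contained in
$\{|I-I_j|<|I_j|/8\}$, biholomorphically onto $\{|\kappa|<7r\}$. Conditions on
$\kappa$ will always refer to this neighbourhood. Choose $L\ge1$ so that
$|\im\theta|\le L$ on the part of $\mathbb B$ over $D_j$.

Take $V$ from Proposition~\ref{prop:moments} for the strip $\Sigma_{q(L+5)}$, and
put $v(\theta)=V(q\theta)$. This function is holomorphic on $\Sigma_{L+5}$, has
period $2\pi/q$, and satisfies \eqref{eq:moments}. As $q$ is odd, $v^*=v$. For
small $\eps>0$, let
\[ K(\theta,I)=K_0(I)+\eps v(\theta). \]
Let $T^\eps$ be the time-one map of the system $\dot\theta=\partial_IK$,
$\dot I=-\partial_\theta K$, followed by the rotation
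$R(\theta,I)=(\theta+2\pi p/q,I)$. For $\eps=0$ this is $T$. For small $\eps$ it
is defined and holomorphic on $\{|\im\theta|\le L+3,\ |\kappa|\le6r\}$, and it
preserves $\varpi$. It commutes with $\sigma$, because
$K\circ\sigma=\overline K$.

The next lemma says that, away from the resonance, $T^\eps$ is conjugate to $T$
itself.

\begin{lemma}\label{lem:model}
For small $\eps$ there is a smooth embedding $\Lambda$ of
$N=\{|\im\theta|\le L+2,\ |\kappa|\le5r\}$ into $(\C/2\pi\Z)\times D_j$ which
commutes with $\sigma$ and tends to the identity in $C^\infty$ as $\eps\to0$. On
the part of $N$ where $|\kappa|\ge3r$, it is holomorphic and satisfies
\[ \Lambda^*\varpi=\varpi,\qquad K\circ\Lambda=K_0,\qquad
T^\eps\circ\Lambda=\Lambda\circ T, \]
the last identity for $|\im\theta|\le L+1$.
\end{lemma}

\begin{proof}
On the annulus $r\le|\kappa(J)|\le6r$ we have $K_0'(J)\neq0$. For $J$ in this
annulus and $|\im\theta|\le L+4$, the equation
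$K_0(P)+\eps v(\theta)=K_0(J)$ therefore has a unique solution close to $J$. It
is given by a convergent series
\[ P(\theta,J)=J+\sum_{k\ge1}b_k(J)\,\eps^kv(\theta)^k, \]
where the $b_k$ are holomorphic on the annulus and real for real $J$. By
\eqref{eq:moments}, the function $P-J$ has zero mean in $\theta$. Let
$S(\theta,J)$ be its primitive in $\theta$ with zero mean. Then $S$ is
holomorphic, has period $2\pi/q$ in $\theta$, satisfies
$S\circ\sigma=\overline S$, and is $O(\eps)$.

The equations
\[ I=J+\partial_\theta S(\theta,J),\qquad\phi=\theta+\partial_JS(\theta,J) \]
define a holomorphic map $\Psi:(\phi,J)\mapsto(\theta,I)$ on
$\{|\im\phi|\le L+3,\ 3r/2\le|\kappa(J)|\le11r/2\}$. It preserves $\varpi$,
commutes with $R$ and $\sigma$, and differs from the identity by $O(\eps)$. By
construction, $K\circ\Psi=K_0$. So $\Psi$ conjugates the flow of $K_0$ to the
flow of $K$, and hence $T^\eps\circ\Psi=\Psi\circ T$ for $|\im\phi|\le L+1$.

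It remains to cut off. Let $\chi$ be a smooth real function of $|\kappa|$, equal
to $0$ for $|\kappa|\le2r$ and to $1$ for $|\kappa|\ge5r/2$. In the coordinates
$(\theta,I)$, put $\Lambda=\mathrm{id}+\chi\cdot(\Psi-\mathrm{id})$. This map
commutes with $\sigma$, since $\sigma$ is real-affine in these coordinates and
preserves $|\kappa|$. For small $\eps$ it is $C^1$-close to the identity, and
thus is an embedding.
\end{proof}

We now treat all the resonances together. On the part of $\mathbb B$ where
$|\kappa_j|\le4r_j$, define a complex $2$-form and a $\C^2$-valued function by
\[ \Omega_j=\Lambda_j^*\varpi-\varpi,\qquad
f_j=\Lambda_j^{-1}\circ T^{\eps_j}\circ\Lambda_j-T . \]
These make sense when $\eps_j$ is small. By Lemma~\ref{lem:model}, both vanish
unless $I$ belongs to
\[ \Delta_j=\{|\kappa_j|\le3r_j\}\subset D_j. \]
Extended by zero, they are smooth on $\mathbb B$, and they tend to zero in
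$C^\infty(\mathbb B)$ as $\eps_j\to0$. We fix $\eps_j>0$ so small that
\begin{equation}\label{eq:small}
\|\Omega_j\|_{C^j(\mathbb B)}+\|f_j\|_{C^j(\mathbb B)}\le2^{-j},\qquad
\sup_{\mathbb B}|\Omega_j|\le h\big(\sqrt{|I_j|}\big),
\end{equation}
and so small that Lemma~\ref{lem:integral} below applies. Each of these
conditions involves only the index $j$. For a set $\cJ$ of positive integers, put
\[ \Omega=\varpi+\sum_{j\in\cJ}\Omega_j,\qquad
\widetilde F=T+\sum_{j\in\cJ}f_j . \]
By \eqref{eq:small}, $\Omega$ and $\widetilde F$ are smooth. They agree with
$\varpi$ and $T$ to infinite order at the origin. They coincide with $\varpi$ and
$T$ on the real plane, where $I\ge0$.

We use the Newlander--Nirenberg theorem \cite{NN} in the following form. Let $E$
be a smooth involutive subbundle of the complexified tangent bundle of a
manifold, such that this bundle is $E\oplus\overline E$. Then near each point
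there are smooth complex coordinates in which $E$ is the bundle of vectors of
type $(0,1)$.

\begin{lemma}\label{lem:structure}
There is a smooth diffeomorphism germ $Z:(\C^2,0)\to(\C^2,0)$, tangent to the
identity and commuting with $\sigma$, such that $Z^*\varpi=\Omega$. The germ
$F=Z\circ\widetilde F\circ Z^{-1}$ is holomorphic, preserves $\varpi$, and
commutes with $\sigma$.
\end{lemma}

\begin{proof}
Near the origin we have
\begin{equation}\label{eq:ident}
d\Omega=0,\quad\Omega\wedge\Omega=0,\quad\sigma^*\Omega=\overline\Omega,\quad
\widetilde F^*\Omega=\Omega,\quad
\widetilde F\circ\sigma=\sigma\circ\widetilde F.
\end{equation}
Indeed, consider a point with $|\kappa_j|<4r_j$ for some $j\in\cJ$. Near this
point, $\widetilde F=\Lambda_j^{-1}\circ T^{\eps_j}\circ\Lambda_j$, and
$\Omega=\Lambda_j^*\varpi$ both near the point and near its image. So
\eqref{eq:ident} follows from the same properties of $\varpi$ and $T^{\eps_j}$.
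Near any other point with $I\neq0$, we have $\widetilde F=T$, and $\Omega=\varpi$
both near the point and near its image, because $T$ preserves $I$. On $\{I=0\}$
the identities hold by continuity.

Since $\Omega=\varpi$ at the origin, $\Omega\wedge\overline\Omega\ne0$ nearby.
Let $E$ be the kernel of $\Omega$ in the complexified tangent bundle. It has rank
two because $\Omega\wedge\Omega=0$. It is complementary to $\overline E$ because
$\Omega\wedge\overline\Omega\neq0$. It is involutive because $d\Omega=0$. Thus
$E$ defines a complex structure, which is the standard one at the origin. For
this structure, $\Omega$ is a closed $(2,0)$-form, hence holomorphic. By
\eqref{eq:ident}, $\widetilde F$ is holomorphic and $\sigma$ is antiholomorphic.

Take a holomorphic chart $Z$ for this structure, tangent to the identity at the
origin. Replacing it by $(Z+\sigma\circ Z\circ\sigma)/2$, we may assume that it
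commutes with $\sigma$. Then $\Omega=Z^*(b\,\varpi)$, where $b$ is holomorphic,
$b\circ\sigma=\bar b$ and $b(0)=1$. Composing $Z$ with the map
$(x,y)\mapsto\big(x,\int_0^yb(x,t)\,dt\big)$, we achieve $b=1$. The assertions
about $F$ follow from \eqref{eq:ident}.
\end{proof}

We call a function \emph{$\Omega$-holomorphic} if it is holomorphic for the
complex structure defined by the kernel of $\Omega$. The last lemma shows that
every perturbed resonance forces a first integral to have a critical point. Put
\[ U_j=\{|\im\theta|<1,\ I\in D_j\}, \]
and note that $|z|\le C\sqrt{|I_j|}$ on $U_j$. In particular,
$U_j\subset\mathbb B$ for large $j$.

\begin{lemma}\label{lem:integral}
Let $j\in\cJ$ be such that $U_j\subset\mathbb B$, and let $\eps_j$ be small
enough. Let $G$ be an $\Omega$-holomorphic function on $U_j$ such that
$G\circ\widetilde F=G$ wherever both sides are defined. Then there is a
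holomorphic function $g$ on $D_j$ such that $g'(I_j)=0$, and $G=g(I)$ at all
points of $U_j$ with $I\notin\Delta_j$.
\end{lemma}

\begin{proof}
For $I\in D_j\setminus\Delta_j$, the function $G$ is holomorphic in the usual
sense and is invariant under $T$. Write $G=\sum_nG_n(I)e^{in\theta}$. By
\eqref{eq:coord},
\[ G_n(I)\big(e^{2\pi in\omega(I)}-1\big)=0. \]
As $\omega$ is not constant, $G_n=0$ for $n\ne0$. Thus $G=g(I)$, with $g$
holomorphic on $D_j\setminus\Delta_j$. We have to extend $g$ across $\Delta_j$.

Since $\Omega=\Lambda^*\varpi$ and $\Lambda$ is close to the identity, the
function $H=G\circ\Lambda^{-1}$ is holomorphic in the usual sense on
\[ \{|\im\theta|<1/2,\ |\kappa|<9r/2\}. \]
Let $J$ be the second component of $\Lambda^{-1}$. For $7r/2<|\kappa|<9r/2$,
Lemma~\ref{lem:model} gives
\begin{equation}\label{eq:HK}
H=g(J),\qquad K=K_0(J).
\end{equation}
Hence $dH\wedge dK=0$ there. By analytic continuation, $dH\wedge dK=0$ on the
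whole domain of $H$.

Choose a real $\theta_0$ with $v'(\theta_0)\ne0$. At the point $(\theta_0,I_j)$
we have $dK\ne0$, so near this point $H$ is a function of $K$. Now
$K(\theta_0,I)=\eps v(\theta_0)\pm\kappa^2$. Therefore $H(\theta_0,\cdot)$ is an
even function of $\kappa$ near $\kappa=0$, and hence in the whole disc
$|\kappa|<9r/2$. It follows that
\[ H(\theta_0,I)=w\big(K(\theta_0,I)\big), \]
where $w$ is holomorphic in the disc of radius $(9r/2)^2$ about
$\eps v(\theta_0)$. For small $\eps$, this disc contains the closed disc of
radius $(4r)^2$ about $0$. Also, the values of $J(\theta_0,I)$ for
$7r/2<|\kappa(I)|<9r/2$ cover a neighbourhood of the circle $|\kappa|=4r$. By
\eqref{eq:HK}, $g=w\circ K_0$ near this circle. So $w\circ K_0$ extends $g$
across $\Delta_j$, and its derivative vanishes at $I_j$ because $K_0'(I_j)=0$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:1}]
Let $\cJ$ be any infinite set, and take $Z$ and $F$ from
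Lemma~\ref{lem:structure}. The restriction of $F$ to $\R^2$ is real-analytic and
area-preserving. On the real plane, $\Omega=\varpi$ and $\widetilde F=T$. Hence
$\Phi=Z|_{\R^2}$ is a smooth area-preserving diffeomorphism, tangent to the
identity, and
\begin{equation}\label{eq:conj}
F=\Phi\circ T\circ\Phi^{-1}\quad\text{on }\R^2 .
\end{equation}
Passing to Taylor series, we see that the Birkhoff normal form of $F$ is $T$.

Let $G_0$ be an analytic first integral of $F$, extended holomorphically to a
neighbourhood of the origin in $\C^2$. The function $G=G_0\circ Z$ is
$\Omega$-holomorphic and invariant under $\widetilde F$. For small $I\ne0$
outside $\bigcup_{j\in\cJ}\Delta_j$, let $g(I)$ be the constant term in the
Laurent expansion of $\xi\mapsto G(\xi,I/\xi)$ near the circle $|\xi|^2=|I|$.
The function $g$ is holomorphic and bounded.

For all large $j\in\cJ$, the set $U_j$ lies in the domain of $G$. By
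Lemma~\ref{lem:integral}, $g$ extends holomorphically across $\Delta_j$, and
$g'(I_j)=0$. By the maximum principle, the extended function is bounded in a
punctured disc about $0$. It is therefore holomorphic at $0$. The zeros $I_j$ of
its derivative accumulate at $0$, so $g$ is constant. By
Lemma~\ref{lem:integral} again, $G$ is constant on an open subset of $U_j$ for
large $j\in\cJ$. Hence $G_0$ is constant.
\end{proof}

\section{Theorem~\ref{thm:2}}\label{sec:thm2}
We keep the notation of Section~\ref{sec:thm1}, and add the subscript $\cJ$ when
the dependence on this set matters.

\begin{lemma}\label{lem:carleman}
The map $\Phi=Z|_{\R^2}$ is of class $C^M$, and is analytic away from the origin.
\end{lemma}

\begin{proof}
The components $Z_1,Z_2$ of $Z$ satisfy $dZ_i\wedge\Omega=0$, since
$\Omega=dZ_1\wedge dZ_2$. With $\bar\partial$ taken in the standard structure,
this gives
\[ \bar\partial Z_i\wedge\varpi=dZ_i\wedge\varpi=dZ_i\wedge(\varpi-\Omega). \]
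Thus $|\bar\partial Z|\le C|\Omega-\varpi|$ near the origin. In particular, $Z$
is holomorphic near each real point other than $0$.

Next, $2\re I=|\re z|^2-|\im z|^2$. So $I\in D_j$ implies
$|\im z|\ge\sqrt{|I_j|}$. By \eqref{eq:small} and the monotonicity of $h$,
\begin{equation}\label{eq:dbar}
|\bar\partial Z(z)|\le C\,h(|\im z|)\le C\,\frac{M_n}{n!}\,|\im z|^n,
\qquad n\ge0 .
\end{equation}
Fix a small $\rho>0$. For a real point $z_0$ with $|z_0|\le\rho$ and a real unit
vector $e$, put $f(t)=Z(z_0+te)$, where $t\in\C$ and $|t|\le\rho$. The
Cauchy--Green formula reads
\[ f(t)=\frac1{2\pi i}\oint_{|s|=\rho}\frac{f(s)}{s-t}\,ds
-\frac1\pi\iint_{|s|<\rho}\frac{\bar\partial f(s)}{s-t}\,dA(s). \]
For real $t$ we have $|\im s|\le|s-t|$. So \eqref{eq:dbar} allows us to
differentiate in real $t$ under the integral sign any number of times, and it
yields
\[ |f^{(n)}(0)|\le C\,n!\,\rho^{-n}+CM_n\iint_{|s|<\rho}\frac{dA(s)}{|s|}
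\le C_1^{n+1}M_n . \]
In the last step we used \eqref{eq:M}. The constant $C_1$ does not depend on
$z_0$, $e$ or $n$. By polarization, the same bound, with a larger constant, holds
for all partial derivatives of $\Phi$ of order $n$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:2}]
There is a family, of the cardinality of the continuum, of infinite sets of
positive integers with pairwise finite intersections. (Enumerate the rationals,
and for each irrational number take one sequence of rationals converging to it.)
For each set $\cJ$ in this family, the germ $F_\cJ$ is as in Theorem~\ref{thm:1}.
It satisfies (i) by \eqref{eq:conj} and Lemma~\ref{lem:carleman}.

To prove (ii), suppose that $\cJ\setminus\cJ'$ is infinite and that
$\Theta\circ F_\cJ=F_{\cJ'}\circ\Theta$ for an analytic area-preserving germ
$\Theta$. Extend $\Theta$ holomorphically, and put
\[ \widetilde\Theta=Z_{\cJ'}^{-1}\circ\Theta\circ Z_\cJ,\qquad
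G=I\circ\widetilde\Theta . \]
The linear part of $\Theta$ preserves area and commutes with an irrational
rotation, so it is a rotation. Hence $G=I+O(|z|^3)$, and
\begin{equation}\label{eq:close}
G=I+O\big(|I_j|^{3/2}\big)\quad\text{on }U_j .
\end{equation}
Let $j\in\cJ\setminus\cJ'$ be large. By \eqref{eq:close}, $\widetilde\Theta$ maps
$U_j$ into the region $|I-I_j|<|I_j|/3$. This disc meets no $D_i$ with $i\ne j$.
Since $j\notin\cJ'$, in this region we have $\Omega_{\cJ'}=\varpi$ and
$\widetilde F_{\cJ'}=T$. Therefore $G$ is $\Omega_\cJ$-holomorphic on $U_j$ and
invariant under $\widetilde F_\cJ$.

Let $g$ be the function given by Lemma~\ref{lem:integral}, so that $g'(I_j)=0$.
The circle $|I-I_j|=|I_j|/5$ lies outside $\Delta_j$, and on it
$g(I)=I+O(|I_j|^{3/2})$ by \eqref{eq:close}. Cauchy's estimate then gives
$g'(I_j)=1+O(|I_j|^{1/2})$, which is a contradiction for large $j$.
\end{proof}

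\section{The multivariate case}
Write the points of $\R^{2d}$ as $(z_1,\dots,z_d)$ with $z_i\in\R^2$. In this
section, $I=(I_1,\dots,I_d)$ denotes the vector of the actions of the $z_i$. A
vector $\alpha\in\R^d$ is \emph{non-resonant} if $1,\alpha_1,\dots,\alpha_d$ are
linearly independent over $\mathbb Q$. A symplectic germ whose linear part
rotates $z_i$ through the angle $2\pi\alpha_i$ then has a Birkhoff normal form.
It rotates $z_i$ through the angle $2\pi\,\partial B/\partial I_i$, for a formal
series $B(I)=\langle\alpha,I\rangle+\cdots$. The next result shows that even a
positive definite Hessian of $B$ does not restore analytic integrability.

\begin{theorem}\label{thm:3}
For every $d\ge1$ and every non-resonant $\alpha\in\R^d$, there exists a
real-analytic symplectic germ $F:(\R^{2d},0)\to(\R^{2d},0)$ whose Birkhoff normal
form is given by $B(I)=\langle\alpha,I\rangle+\frac12|I|^2$ and whose only
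analytic first integrals are the constants.
\end{theorem}

\begin{proof}
Let $F_i$ be the germ from Theorem~\ref{thm:1} for the series
$\omega_i(t)=\alpha_i+t$, and let $\Phi_i$ be a formal normalizing transformation
of $F_i$. The product $F=F_1\times\dots\times F_d$ has the required normal form.

A formal series invariant under this normal form is a series in the actions.
Indeed, subtract from it all the monomials $\xi^a\eta^b$ with $a=b$. The lowest
homogeneous part of the remainder is invariant under the linear part of the
normal form. That linear map multiplies $\xi^a\eta^b$ by
$e^{2\pi i\langle a-b,\alpha\rangle}\ne1$, so the remainder is zero.

Consequently, an analytic first integral $G$ of $F$ is a formal series in
$J_1(z_1),\dots,J_d(z_d)$, where $J_i=I_i\circ\Phi_i^{-1}$. Expand $G$ in powers
of the coordinates of $z_2,\dots,z_d$. Each coefficient is a convergent series in
$z_1$, and is also a formal series in $J_1$. It is therefore an analytic first
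integral of $F_1$, hence a constant. So $G$ does not depend on $z_1$. The same
argument applies to the other variables.
\end{proof}

\begin{thebibliography}{99}
\bibitem{Be} P. Berger, Analytic pseudo-rotations, \emph{Ann. of Math. (2)} 199
(2024).

\bibitem{Bi} G. D. Birkhoff, \emph{Dynamical Systems}, Amer. Math. Soc., 1927.

\bibitem{Br} A. D. Bruno, Analytical form of differential equations,
\emph{Trans. Moscow Math. Soc.} 25 (1971), 131--288.

\bibitem{BKS} L. Buhovsky, A. Kiro and S. Sodin, Power substitution in
quasianalytic Carleman classes, \emph{Israel J. Math.} 235 (2020).

\bibitem{DK} J. J. Duistermaat and W. van der Kallen, Constant terms in powers of
a Laurent polynomial, \emph{Indag. Math.} 9 (1998), 221--231.

\bibitem{Dy} E. M. Dyn'kin, Pseudoanalytic extension of smooth functions. The
uniform scale, \emph{Amer. Math. Soc. Transl. (2)} 115 (1980), 33--58.

\bibitem{EFK} L. H. Eliasson, B. Fayad and R. Krikorian, Around the stability of
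KAM tori, \emph{Duke Math. J.} 164 (2015), 1733--1775.

\bibitem{FF} G. Farr\'e and B. Fayad, Instabilities of invariant quasi-periodic
tori, \emph{J. Eur. Math. Soc.} 24 (2022).

\bibitem{Ito} H. Ito, Convergence of Birkhoff normal forms for integrable
systems, \emph{Comment. Math. Helv.} 64 (1989), 412--461.

\bibitem{Kr} R. Krikorian, On the divergence of Birkhoff normal forms,
\emph{Publ. Math. IH\'ES} 135 (2022), 1--181; arXiv:1906.01096.

\bibitem{LS} R. de la Llave and M. Saprykina, Convergence of the Birkhoff normal
form sometimes implies convergence of a normalizing transformation,
arXiv:2103.13535.

\bibitem{Ma} B. Malgrange, Travaux d'\'Ecalle et de Martinet--Ramis sur les
syst\`emes dynamiques, S\'eminaire Bourbaki, expos\'e 582, \emph{Ast\'erisque}
92--93 (1982).

\bibitem{NN} A. Newlander and L. Nirenberg, Complex analytic coordinates in
almost complex manifolds, \emph{Ann. of Math. (2)} 65 (1957), 391--404.

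\bibitem{PM} R. P\'erez-Marco, Convergence or generic divergence of the Birkhoff
normal form, \emph{Ann. of Math. (2)} 157 (2003), 557--574.

\bibitem{Ru} H. R\"ussmann, \"Uber die Normalform analytischer Hamiltonscher
Differentialgleichungen in der N\"ahe einer Gleichgewichtsl\"osung,
\emph{Math. Ann.} 169 (1967), 55--72.

\bibitem{Ru2} H. R\"ussmann, Stability of elliptic fixed points of analytic
area-preserving mappings under the Bruno condition, \emph{Ergodic Theory Dynam.
Systems} 22 (2002), 1551--1573.

\bibitem{Si} C. L. Siegel, \"Uber die Existenz einer Normalform analytischer
Hamiltonscher Differentialgleichungen in der N\"ahe einer
Gleichgewichtsl\"osung, \emph{Math. Ann.} 128 (1954), 144--170.
\end{thebibliography}

\end{document}
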